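\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[top=1in,bottom=1in,left=1in,right=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fH}{\mathfrak{H}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Why do two modular equations force modularity?}
\author{Claude}
\date{Autonomous unpublished manuscript}

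\begin{abstract}
The genus zero property in monstrous moonshine follows from a theorem of Cummins and Gannon, which requires infinitely many modular equations of a prescribed shape. We show that modularity follows from two equations of arbitrary shape: if $f$ is a formal Laurent series, and $f(q^m)$ and $f(q^n)$ are algebraic over $\bC(f(q))$ for multiplicatively independent $m$ and $n$, then $f$ is an algebraic function of $q$ or of $j(q)$. We deduce the conjecture of Cohn, McKay and Cummins, that a series satisfying classical modular equations at two primes is a Hauptmodul for a congruence group or has the form $q^{-1}+\xi q$. Both results come from a rigidity theorem for commuting correspondences on algebraic curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Suppose that someone hands us a formal Laurent series $f(q)$, and tells us two things about it: there is a polynomial relation between $f(q)$ and $f(q^2)$, and there is another between $f(q)$ and $f(q^3)$. We are not shown the polynomials, and we are told nothing about the size or the arithmetic nature of the coefficients of $f$. We might guess that $f$ is an algebraic function of $q$. After some thought we might remember the modular equations of the elliptic modular function $j$, and allow algebraic functions of $j$ as well. In this paper, we show that there are no other possibilities.

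The question comes from moonshine. In \cite{C22}, Carnahan asks how much of the monster can be recovered from the vertex algebra $V^\natural$ without modern finite group theory. His upper bounds on the order of $\Aut V^\natural$ at large primes rest on the fact that the McKay-Thompson series are Hauptmoduln. The algebraic input to this fact is a system of recursions found by Borcherds \cite{B92}, which yields modular equations. The passage from modular equations to modular functions is the theorem of Cummins and Gannon \cite{CG97}. It asks for equations of all orders $n \equiv 1 \pmod N$, with exactly the shape of those for $j$, and for algebraic integer coefficients. The related results in \cite{Ko99}, \cite{Cu02} and \cite{C10} also use infinitely many orders, as does the recent work on replicable functions in \cite{CS26} and \cite{SS26}.

It has long been expected that far less is needed. Cohn and McKay \cite{CM96} treated the orders 2 and 3 by computer, and conjectured that any two primes leave only finitely many solutions. Cummins conjectured that for any two primes, and for arbitrary complex coefficients, each solution is a Hauptmodul or one of the ``modular fictions'' $q^{-1}+\xi q$ (see Conjecture 1 in \cite{G05}).

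We prove three theorems, each of which is used for the next.
\begin{enumerate}
\item (Theorem \ref{thm:rigidity}) Let $\bZ^2$ act on an algebraic closure of $\bC(x)$, fixing $\bC$, so that no nonzero element maps the function field of a curve onto itself. Then the resulting correspondences are Hecke correspondences on an arithmetic quotient of the upper half-plane $\fH$, or they come from affine maps on a finite quotient of $\bC/\bZ$ or of an elliptic curve.
\item (Theorem \ref{thm:modularity}) Let $f \in \bC((q))$ be nonconstant, and let $m,n \geq 2$ be multiplicatively independent integers. Then $f(q^m)$ and $f(q^n)$ are both algebraic over $\bC(f)$ if and only if $f$ is algebraic over $\bC(q)$ or over $\bC(j)$.
\item (Theorem \ref{thm:genus-zero}) The conjectures of Cohn--McKay and Cummins hold, and the level of each Hauptmodul that occurs is prime to the two given primes.
\end{enumerate}
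Thus modularity is caused by the mere existence of two commuting equations. The classical shape of the equations is needed only afterwards, to obtain genus zero and the congruence property.

The second statement also belongs to the study of Mahler's functional equations \cite{Mah76}, \cite{Z98}. For linear equations with coefficients in $\bC(q)$, Adamczewski and Bell \cite{AB17} showed that two independent equations force $f$ to be rational. When $f(q^m)$ and $f(q^n)$ are rational functions of $f(q)$, our statement reduces to Ritt's theorem on commuting rational functions \cite{R23}, and Medvedev, Nguyen and Scanlon \cite{MNS22} treat equations of polynomial type with coefficients depending on $q$. The function $j$ does not appear in any of these settings, since its equations are multivalued in both directions.

The proof of the first statement is a study of ramification. We attach a curve to each dilate of a suitable polygon in $\bZ^2$. When the polygon grows by one step, the new curve can branch over the old one only at points for which an entire side of the polygon stays in a fixed finite set. Such points are exponentially rare, so the genus grows at most linearly with the degree, and this produces an orbifold structure for which all of the correspondences are unramified.

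Several ideas are borrowed. The use of a locally compact automorphism group of a field to study uniformization goes back to Piatetski-Shapiro and Shafarevich \cite{PS66}, and our polygon comes from Willis's structure theory for such groups \cite{W04}. The first part of Lemma \ref{lem:complete} is known in sharper forms \cite{Kr18}, \cite{Be23}. The passage to Galois closures in Proposition \ref{prop:orbifold} is modeled on an argument of Pakovich \cite{P18}, and the application of Margulis's theorem to unramified correspondences follows Mochizuki \cite{Mo98}. Continuing a series by comparing two modular equations is an idea found in \cite{Ko99} and \cite{CG97}, and the use of $SL_2(\bZ[1/p])$ to detect congruence subgroups of $SL_2(\bZ)$ is due to Serre.

\section{Function fields and their sizes}

In this section and the next, $\Omega$ is an algebraically closed field of transcendence degree one over $\bC$.

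\subsection{Basic definitions}

\begin{defn}
A \textbf{function field} is a subfield $L \subset \Omega$ that strictly contains $\bC$ and is finitely generated over it. We write $X_L$ for its smooth projective curve, and $g_L$ for the genus. A \textbf{place} is an equivalence class of nontrivial valuations of $\Omega$ that are trivial on $\bC$.
\end{defn}

A place determines a point on each $X_L$, and $\Gal(\Omega/L)$ is transitive on the places over a given point. For $L \subset L'$, the map $X_{L'} \to X_L$ is unramified at the point given by a place $v$ if and only if $L'$ lies in the $v$-adic closure of $L$.

The compositum of two function fields is finite over both. We may therefore compare all function fields with a fixed one $K$, which we will choose shortly.

\begin{defn}
The \textbf{size} of a function field $L$ is $|L| = [LK:K]/[LK:L]$, and we set
\[ \chi(L) = \frac{2g_L-2}{|L|}. \]
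The \textbf{weight} of a finite subset $Z \subset X_L$ is $\#Z/|L|$. For $L \subset L'$, we write $\br(L'/L)$ for the weight of the set of branch points of $X_{L'} \to X_L$ in $X_L$.
\end{defn}

We have $|L'| = [L':L]\,|L|$, so taking the preimage of a finite set does not increase its weight. In particular, $\br(L'M/LM) \leq \br(L'/L)$ for any function field $M$. If $e_y$ denotes the ramification index of $y \in X_{L'}$ over $X_L$, then the Riemann-Hurwitz formula reads $\chi(L') - \chi(L) = \sum_y (e_y-1)/|L'|$. Hence
\begin{equation} \label{eq:hurwitz}
\frac{\br(L'/L)}{[L':L]} \leq \chi(L') - \chi(L) \leq \br(L'/L).
\end{equation}

\subsection{A good choice of curve}

Let $A \cong \bZ^2$ act on $\Omega$ by $\bC$-automorphisms $\phi_a$, $a \in A$. Until the end of Section \ref{sec:commuting}, we assume:
\begin{equation} \label{eq:hyp}
\text{if } a \neq 0, \text{ then } \phi_a(L) \neq L \text{ for every function field } L.
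\end{equation}

We need one result from the theory of topological groups. In Willis's language, it says that a finitely generated abelian group has a common tidy subgroup, and it computes the scale function.

\begin{thm} (\cite{W04}, Theorem 5.5 and Section 6) \label{thm:willis}
Let $G$ be a totally disconnected locally compact group, and let $H$ be a finitely generated abelian subgroup. Then there exist a compact open subgroup $U$, finitely many nonzero homomorphisms $\rho_i: H \to \bZ$, and integers $t_i > 1$, such that for all $h \in H$,
\[ [U : U \cap hUh^{-1}] = \prod_i t_i^{\max(\rho_i(h),0)}. \]
\end{thm}

We apply this to $\Aut(\Omega/\bC)$, topologized so that the profinite groups $\Gal(\Omega/L)$ are open. A compact open subgroup $U$ contains some $\Gal(\Omega/L)$ as a normal subgroup of finite index, so $U = \Gal(\Omega/K)$ for the function field $K = L^U$. From now on, $K$ is the field obtained from Theorem \ref{thm:willis}, and we write $X = X_K$ and $K_a = \phi_a(K)$. Thus
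\[ d(a) := [KK_a:K] = \prod_i t_i^{\max(\rho_i(a),0)}, \qquad [K_aK_b:K_a] = d(b-a). \]
The function $\Delta(a) = d(-a)/d(a) = |K_a|^{-1}$ is a homomorphism, which we extend continuously to $A \otimes \bR$. For any function field $L$, we have
\begin{equation} \label{eq:scaling}
|\phi_a(L)| = \Delta(a)^{-1}|L|, \qquad \chi(\phi_a(L)) = \Delta(a)\chi(L).
\end{equation}

\begin{defn}
We call the $\rho_i$ \textbf{roots}. A vector in $A \otimes \bR$ is \textbf{regular} if no root vanishes on it. We say that $c$ lies \textbf{between} $a$ and $b$ if $\rho_i(c)$ lies in the closed interval with endpoints $\rho_i(a)$ and $\rho_i(b)$ for every $i$.
\end{defn}

If all roots vanish on $a \in A$, then $K_a = K$, so $a = 0$ by \eqref{eq:hyp}. Thus there are two linearly independent roots.

\begin{lem} \label{lem:between}
If $c$ lies between $a$ and $b$ in $A$, then $K_c \subset K_aK_b$, and the fields $K_aK_c$ and $K_cK_b$ are linearly disjoint over $K_c$.
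\end{lem}
\begin{proof}
We have $[K_aK_cK_b:K_a] \leq d(c-a)\,d(b-c) = d(b-a) = [K_aK_b:K_a]$. The inequality must be an equality, and both claims follow.
\end{proof}

Let $E$ be the compositum of all $K_a$. It is stable under $A$. For $a \in A$ and integers $i \leq k$, we write
\[ K_a[i,k] = K_{ia}K_{ka}. \]
By Lemma \ref{lem:between}, this field contains $K_{ha}$ for $i \leq h \leq k$, and if $a$ is regular, then $E = \bigcup_N K_a[-N,N]$.

For a place $v$, let $x_a(v) \in X$ be the point given by the restriction of $v \circ \phi_a$ to $K$. It depends only on the restriction of $v$ to $K_a$. In particular, a point on the curve of $K_a[0,N]$ has \textbf{coordinates} $x_0, x_a, \ldots, x_{Na}$ in $X$.

\section{Commuting correspondences} \label{sec:commuting}

\subsection{Paths in a finite set}

Fix a nonzero $a \in A$, and let $Y$ be the curve of $KK_a$. Its two coordinates are maps $\pi_0, \pi_1: Y \to X$ of degrees $d(a)$ and $d(-a)$. We view $X$ as a directed graph, with an arrow from $\pi_0(y)$ to $\pi_1(y)$ for each $y \in Y$. We wish to show that few long paths stay inside a given finite set, and we first isolate the sets from which there is no escape.

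\begin{defn}
A subset $Z \subset X$ is \textbf{complete} for $a$ if $\pi_0^{-1}(Z) = \pi_1^{-1}(Z)$. If $d(a) = d(-a)$, we let $D(a)$ be the union of all finite complete sets. Otherwise, we let $D(a)$ be empty.
\end{defn}

\begin{lem} \label{lem:complete}
The set $D(a)$ is finite. Furthermore, for any place $v$ and any $b \in A$, we have $x_b(v) \in D(a)$ if and only if $x_0(v) \in D(a)$.
\end{lem}
\begin{proof}
We may assume $d(a) = d(-a)$. Complete sets are unions of connected components of the graph. If $D(a)$ is infinite, there are therefore disjoint nonempty finite complete sets $Z_0, Z_1, \ldots$ containing no branch point of $\pi_0$ or $\pi_1$. For $i \geq 1$, choose a differential $\omega_i$ on $X$ whose only poles are simple, with residue $1/\#Z_i$ at each point of $Z_i$ and $-1/\#Z_0$ at each point of $Z_0$. The $\omega_i$ are linearly independent, while each $\pi_0^*\omega_i - \pi_1^*\omega_i$ lies in the finite dimensional space of holomorphic differentials on $Y$. Hence there are two linearly independent differentials killed by $\pi_0^* - \pi_1^*$. Their ratio is a nonconstant function fixed by $\phi_a$, contradicting \eqref{eq:hyp}.

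For the second claim, let $Z' = \{x_0(v) \mid x_b(v) \in D(a)\}$, which is a finite set. It suffices to show that $Z'$ is complete, since the converse implication then follows on replacing $b$ by $-b$ and $v$ by $v \circ \phi_b$.

Let $H \subset U$ be the subgroup fixing all $K_{ia}$, $i \in \bZ$, pointwise. Let $W$ be the union of the $H$-orbits of the places $v$ with $x_b(v) \in D(a)$. Since $D(a)$ is complete and $\phi_a$ normalizes $H$, the set $W$ is stable under $\phi_a$. It is also stable under $U'H$, where $U'$ is an open normal subgroup of $U$ that fixes $K_b$ pointwise. The fixed field of $U'H$ is a function field contained in $\bigcup_m K_a[-m,m]$, so $W$ is stable under $\Gal(\Omega/K_a[-m,m])$ for some $m$.

Conjugating by powers of $\phi_a$, we see that $W$ is stable under both $\Gal(\Omega/K_a[0,2m])$ and $\Gal(\Omega/K_a[-2m,0])$. These open subgroups generate $U$, because the two fields intersect in $K$ by Lemma \ref{lem:between}. Thus $W$ is the set of all places over $Z'$, and its stability under $\phi_a$ says that $Z'$ is complete.
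\end{proof}

\begin{lem} \label{lem:paths}
Let $S \subset X$ be finite and disjoint from $D(a)$. Then there are constants $C$ and $\theta < 1$ such that for all $N$, the curve of $K_a[0,N]$ has at most
\[ C\theta^N \max(d(a),d(-a))^N \]
points with all coordinates in $S$.
\end{lem}
\begin{proof}
Projection to the first or last coordinate gives the bound $\#S \cdot \min(d(a),d(-a))^N$. We may therefore assume that $d(a) = d(-a) = d$, and that $S$ is nonempty. We must show that the weight of our set of points decays exponentially.

Suppose first that the graph induced on $S$ is strongly connected. Since $S$ is not complete, some arrow leaves $S$ or enters $S$, and after replacing $a$ with $-a$ if necessary, some arrow leaves $S$. For $x,x' \in S$, let $dQ_{x,x'}$ be the sum of the ramification indices of $\pi_0$ at the arrows from $x$ to $x'$. The non-negative matrix $Q$ has row sums at most 1, and some row sum is less than 1. By strong connectedness, its spectral radius is less than 1.

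By Lemma \ref{lem:between}, the curve of $K_a[0,h+1]$ is the normalization of the fiber product over $X$ of $Y$ and the curve of $K_a[0,h]$. Given a point $z$ of the latter curve and an arrow $y$ starting at its last coordinate, the ramification indices over $z$ of the points above $(z,y)$ add up to the index of $\pi_0$ at $y$. By induction, the number of our points, counted with their ramification indices over the first coordinate, is $d^N$ times the sum of the entries of $Q^N$. This proves the strongly connected case.

In general, a path in $S$ never returns to a strongly connected component that it has left. For large $N$, it therefore spends $N' = \lfloor N/\#S \rfloor - 1$ consecutive steps in one component. There are $O(N)$ choices of component and starting time. For each choice, the corresponding points lie over a subset of the curve of some $K_a[i,i+N']$ whose weight is exponentially small in $N'$.
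\end{proof}

\subsection{Bounding the genus}

We now use the fact that $A$ has rank two.

\begin{prop} \label{prop:bounded}
The numbers $\chi(L)$, for function fields $L \subset E$, are bounded above. If $\Delta$ is nontrivial, they are all at most $0$.
\end{prop}
\begin{proof}
The kernels of the roots form $r \geq 2$ rational lines in $A \otimes \bR$. Let $u_1, \ldots, u_{2r}$ be the primitive lattice vectors on these lines, in cyclic order, with indices taken modulo $2r$. Set
\[ w_1 = -(u_1 + \cdots + u_r), \qquad w_{k+1} = w_k + 2u_k. \]
The $w_k$ are the vertices of a convex polygon $P = -P$ with $0$ in its interior. The lattice points on the $k$th side of $nP$ are $nw_k + iu_k$ for $0 \leq i \leq 2n$. No root takes opposite signs on $u_{k-1}$ and $u_k$, so we have the following property:
\begin{quote}
$(*)$ The vertex $nw_k$ lies between any point on side $k-1$ of $nP$ and any point on side $k$.
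\end{quote}

Let $L_n$ be the compositum of the fields $K_{mw_k}$ for $0 \leq m \leq n$ and all $k$. By Lemma \ref{lem:between}, it contains $K_b$ for each lattice point $b$ on the boundary of $mP$, $m \leq n$. Any regular lattice vector has arbitrarily large multiples on such boundaries, so $E = \bigcup_n L_n$. Let $S \subset X$ be the set of branch points of $L_1/K$, and let $D = \bigcup_k D(u_k)$.

We claim that if $L_{n+1}/L_n$ is ramified at a place $v$, then there is a side of $nP$ such that $x_b(v) \in S$ for all of its lattice points $b$. Otherwise, for each $k$ we may choose $b_k$ on side $k$ with $x_{b_k}(v) \notin S$. Then $K_{b_k+w_k}$ lies in the $v$-adic closure of $K_{b_k}$, hence in that of $L_n$. The point $b_k + w_k$ lies on side $k$ of $(n+1)P$. By $(*)$ and Lemma \ref{lem:between}, the closure of $L_n$ contains every $K_{(n+1)w_k}$. Thus it contains $L_{n+1}$, and the claim follows.

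Now consider the branch points of $L_{n+1}/L_n$ that do not lie over $D \subset X$. By the claim and Lemma \ref{lem:complete}, each of them lies, for some $k$, over a point on the curve of $\phi_{nw_k}(K_{u_k}[0,2n])$ with all coordinates in $S \setminus D$. This field has size $d(u_k)^{2n}/\Delta(nw_k)$. By Lemma \ref{lem:paths}, with constants chosen uniformly in $k$, such points form a set of weight at most
\[ C\theta^{2n}\max\bigl(\Delta(nw_k), \Delta(nw_{k+1})\bigr) \leq C(\theta\Lambda)^n, \qquad \text{where } \Lambda = \max_k \Delta(w_k). \]
If $\delta_n$ is the weight of the preimage of $D$ in $X_{L_n}$, then the points over $D$ contribute exactly $\delta_n - \delta_{n+1}$ to $\chi(L_{n+1}) - \chi(L_n)$. Summing the Riemann-Hurwitz formula, we obtain
\begin{equation} \label{eq:growth}
\chi(L_n) \leq \chi(K) + \#D + 2rC\sum_{m<n} (\theta\Lambda)^m.
\end{equation}
If $\Delta$ is trivial, then $\Lambda = 1$, and we are done because $\chi$ is increasing.

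If $\Delta$ is nontrivial, then $\Lambda > 1$, and near a suitable vertex we find a regular rational point $b$ on the boundary of $P$ with $\Delta(b) > \max(1,\theta\Lambda)$. Given $L \subset E$, choose $m > 0$ with $mb \in A$ and $L \subset K_{-mb}K_{mb}$. For any multiple $n \geq 2m$ of $m$, we have $\phi_{(n-m)b}(L) \subset K_{(n-2m)b}K_{nb} \subset L_n$. By \eqref{eq:scaling} and \eqref{eq:growth},
\[ \Delta(b)^{n-m}\chi(L) \leq \chi(L_n) \leq O\bigl(n\max(1,\theta\Lambda)^n\bigr). \]
Letting $n$ grow, we find that $\chi(L) \leq 0$.
\end{proof}

\subsection{The orbifold structure}

\begin{defn}
An \textbf{orbifold structure} on a smooth projective curve is a function $\nu$ from the curve to $\{1,2,\ldots,\infty\}$ that equals 1 outside a finite set. Points with $\nu = \infty$ are called \textbf{punctures}. A nonconstant map $\pi: (Y,\nu') \to (X,\nu)$ is a \textbf{covering} if $\nu(\pi(y)) = e_y\nu'(y)$ for all $y \in Y$.
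\end{defn}

\begin{prop} \label{prop:orbifold}
There is an orbifold structure $\nu$ on $X$ satisfying
\[ 2g_K - 2 + \sum_{x \in X} \left(1 - \frac{1}{\nu(x)}\right) \geq 0, \]
such that for each $b \in A$, the curve of $KK_b$ has an orbifold structure for which both projections to $(X,\nu)$ are coverings.
\end{prop}
\begin{proof}
Choose a regular $a \in A$ on which one root is positive and another is negative, and abbreviate $K_a[i,k]$ to $K[i,k]$. Then the sizes of $K[0,N]$ and $K[-N,0]$ tend to infinity. For fixed $m \geq 0$, we have
\[ \chi(K[-N,m]) - \chi(K[-N,0]) \to 0 \qquad \text{as } N \to \infty. \]
Indeed, if $\Delta$ is trivial, these are terms $N+m$ and $N$ of the bounded increasing sequence $\chi(K[0,n])$. If not, both terms tend to zero, since $-2/|L| \leq \chi(L) \leq 0$. By \eqref{eq:hurwitz}, we conclude that $\br(K[-N,m]/K[-N,0]) \to 0$.

Let $F^+$ be the Galois closure of $K[0,m]$ over $K$. Because $K[0,m]$ and $K[-N,0]$ are linearly disjoint over $K$, the field $F^+K[-N,0]$ is the Galois closure of $K[-N,m]$ over $K[-N,0]$, and so it has the same branch points. The same reasoning applies to the Galois closure $F^-$ of $K[-m,0]$ over $K$. Setting $F_m = F^+F^-$ and extending the base to $K[-N,N]$, we obtain
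\begin{equation} \label{eq:absorb}
\br\bigl(F_mK[-N,N]/K[-N,N]\bigr) \to 0 \qquad \text{as } N \to \infty.
\end{equation}
By \eqref{eq:hurwitz}, $\chi(F_m) \leq \sup_{L \subset E}\chi(L)$, which is finite by Proposition \ref{prop:bounded}.

Let $\nu_m(x)$ be the ramification index of the Galois extension $F_m/K$ over $x$. Then $\nu_m(x)$ divides $\nu_{m+1}(x)$, and
\[ \chi(F_m) = 2g_K - 2 + \sum_x \left(1 - \frac{1}{\nu_m(x)}\right). \]
Each nonzero summand is at least $1/2$, so $\nu = \sup_m \nu_m$ is an orbifold structure. The inequality in the statement follows from $\chi(F_m) \geq -2/|F_m|$.

It remains to describe $\nu$ in a way that is visibly invariant under $A$. For a function field $L \subset E$ and $y \in X_L$, set
\[ \mu_L(y) = \inf_{L \subset L' \subset E} \frac{\#\{\text{points of } X_{L'} \text{ over } y\}}{[L':L]}. \]
The ratio does not increase as $L'$ grows, so the infimum is also a limit. If a point over $x$ on the curve of $K[-N,N]$ is not a branch point of the extension in \eqref{eq:absorb}, then its ramification index over $x$ is a multiple of $\nu_m(x)$. Hence $\mu_K(x) \leq 1/\nu(x)$.

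Now let $K \subset L \subset E$, and let $y \in X_L$ lie over $x$ with index $e_y$. Every function field between $K$ and $E$ lies in some $F_m$, so its ramification indices over $x$ divide $\nu(x)$ when this is finite. Therefore $\mu_L(y) \geq e_y/\nu(x)$. On the other hand,
\[ \sum_{y \mapsto x} \mu_L(y) = [L:K]\,\mu_K(x) \leq \sum_{y \mapsto x} \frac{e_y}{\nu(x)}. \]
Thus $\mu_L(y) = e_y/\nu(x)$ for all $y$. In other words, $1/\mu_L$ is an orbifold structure making $X_L \to (X,\nu)$ a covering. The definition of $\mu_L$ involves only $L$ and $E$, and $\phi_b$ preserves $E$. If $L$ also contains $K_b$, we may apply what we have shown to $\phi_{-b}(L)$, and we find that the map $X_L \to X$ given by $\phi_b$ is a covering for the same structure. We take $L = KK_b$.
\end{proof}

We recall Margulis's criterion (\cite{Mar91}, Chapter IX): a lattice in $PSL_2(\bR)$ that has infinite index in its commensurator is arithmetic. An arithmetic lattice with a cusp is conjugate to a group commensurable with $PSL_2(\bZ)$, and the commensurator of such a group is $PGL_2(\bQ)^+$.

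\begin{thm} \label{thm:rigidity}
Let $\Omega$ be algebraically closed of transcendence degree one over $\bC$. Let $A \cong \bZ^2$ act on $\Omega$ by $\bC$-automorphisms $\phi_a$, such that no nonzero element maps a function field onto itself. Then there exist a function field $K$ and an orbifold structure $\nu$ on $X = X_K$, such that for each $a \in A$, both projections from the curve of $K\phi_a(K)$ to $(X,\nu)$ are coverings for a common orbifold structure. Furthermore, after removing the punctures, one of the following holds:
\begin{enumerate}
\item $(X,\nu)$ is the quotient of $\bC/\bZ$ or of an elliptic curve by a finite group, and each of these correspondences is induced by an affine map of $\bC$.
\item $(X,\nu) = \Gamma \backslash \fH$ for an arithmetic lattice $\Gamma \subset PSL_2(\bR)$, and each of these correspondences is induced by an element of the commensurator of $\Gamma$.
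\end{enumerate}
\end{thm}
\begin{proof}
We take $K$ and $\nu$ as in Proposition \ref{prop:orbifold}. By uniformization, the universal cover of the orbifold is $\bC$ if the inequality there is an equality, and $\fH$ otherwise. Two coverings from one orbifold to $(X,\nu)$ differ by an automorphism of the universal cover. In the Euclidean case, this gives the first alternative.

In the hyperbolic case, $(X,\nu) = \Gamma \backslash \fH$ for a lattice $\Gamma$, and the correspondence attached to $a$ is induced by some $g$ in the commensurator. Since $K$ and $K_a$ generate its function field, we have $d(a) = [\Gamma : \Gamma \cap g^{-1}\Gamma g]$. This is at most the index of $\Gamma$ in its commensurator. The function $d$ is unbounded, so $\Gamma$ is arithmetic.
\end{proof}

\section{Modularity}

Let $\bK = \bigcup_N \bC((q^{1/N}))$ be the algebraically closed field of formal Puiseux series. We write $q = e^{2\pi i\tau}$. A map $\beta(\tau) = \lambda\tau + b$ with $\lambda \in \bQ_{>0}$ and $b \in \bQ$ acts on $\bK$ by the substitution $q^s \mapsto e^{2\pi i sb}q^{\lambda s}$, and we denote the image of $h$ by $h \circ \beta$ or $h(\lambda\tau+b)$.

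\begin{thm} \label{thm:modularity}
Let $f \in \bC((q))$ be nonconstant, and let $m, n \geq 2$ be multiplicatively independent integers. Then $f(q^m)$ and $f(q^n)$ are both algebraic over $\bC(f(q))$ if and only if $f$ is algebraic over $\bC(q)$ or over $\bC(j(q))$.
\end{thm}
\begin{proof}
Let $\Omega$ be the algebraic closure of $\bC(f)$ in $\bK$. The first condition says that $\Omega$ is stable under $q \mapsto q^\lambda$ for all $\lambda$ in $A = m^\bZ n^\bZ \cong \bZ^2$. This holds if $\Omega$ contains $q$, and by the classical modular equations, it holds if $\Omega$ contains $j$.

Conversely, suppose $\Omega$ is stable under $A$. The $q$-adic value group of a function field is a nonzero cyclic subgroup of $\bQ$, and substitution by $\lambda$ multiplies it by $\lambda$. Thus Theorem \ref{thm:rigidity} applies, and yields $K$ and $\nu$. Let $Y$ be the curve of the correspondence attached to $q \mapsto q^m$, and let $x \in X$ and $y \in Y$ be the points given by the $q$-adic valuation. Both projections $\pi_0, \pi_1$ take $y$ to $x$, and their ramification indices at $y$ differ by the factor $m$. Both are coverings, so $x$ is a puncture.

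Let $z$ be a coordinate on the universal cover, chosen so that $x$ corresponds to $z \to i\infty$. In the Euclidean case, the orbifold is $\bC/\bZ$ or its quotient by $z \mapsto -z$, and $t = e^{2\pi i z}$ is a local parameter at $x$ that is algebraic over $K$. In the hyperbolic case, we may choose $z$ so that $\Gamma$ is commensurable with $PSL_2(\bZ)$, and then $t = e^{2\pi i z/w}$ is a local parameter at $x$ for some rational $w > 0$. The inclusion $K \subset \bK$ extends to the completion $\bC((t))$, so $t$ becomes a Puiseux series $t(q)$ of positive valuation.

The functions $z \circ \pi_0$ and $z \circ \pi_1$ near $y$ differ by an automorphism of $\bC$ or $\fH$ that fixes $\infty$, hence is affine. Therefore $\pi_1^*(dt/t) = c\,\pi_0^*(dt/t)$ for a constant $c$. Writing $dt/t = h(q)\,dq/q$, where $h$ has valuation zero, this says that $m\,h(q^m) = c\,h(q)$. The constant terms give $c = m$, and then $h$ can have no lowest nonconstant term. Thus $t = \kappa q^s$ for some $\kappa \in \bC^\times$ and $s \in \bQ_{>0}$.

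In the Euclidean case, we conclude that $q \in \Omega$. In the hyperbolic case, the elements of $K$ are the expansions of $\psi(sw\tau + b)$, where $\psi$ runs over the modular functions for $\Gamma$ and $b \in \bC$ is a constant. Our correspondence is then induced by $z \mapsto mz + (1-m)b$. This map lies in the commensurator $PGL_2(\bQ)^+$, so $b$ is rational. Hence the elements of $K$ are algebraic over $\bC(j(\tau))$, and $j \in \Omega$.
\end{proof}

\begin{rem}
One equation is not enough. For each $c \in \bC$, the equation $f(q^2) = f(q)^2 + c$ has a solution $f = q^{-1} + O(q)$. It is algebraic over $\bC(q)$ only for $c \in \{0,-2\}$ \cite{BB93}. It is never algebraic over $\bC(j)$, because the substitution $q \mapsto q^2$ changes the size of $\bC(f)$ but preserves that of $\bC(j)$.
\end{rem}

We obtain a criterion for modularity in any genus.

\begin{cor} \label{cor:finite-index}
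Let $f(q)$ be meromorphic on the unit disc and transcendental over $\bC(q)$. Suppose $f(q^m)$ and $f(q^n)$ are algebraic over $\bC(f)$, for multiplicatively independent $m,n \geq 2$. Then $f$ is a modular function for a finite index subgroup of $SL_2(\bZ)$. If $f$ is holomorphic on $\fH$ and has integer coefficients, then it is invariant under a congruence subgroup.
\end{cor}
\begin{proof}
By Theorem \ref{thm:modularity}, $f$ is a root of a polynomial over $\bC(j)$. All $f \circ \gamma$ for $\gamma \in SL_2(\bZ)$ are roots of the same polynomial, so there are finitely many of them, and they are meromorphic at the cusp. The unbounded denominators theorem \cite{CDT25} asserts that a modular form for a finite index subgroup with integer coefficients is invariant under a congruence subgroup. We apply it to $\eta^{24k}f$ for large $k$.
\end{proof}

\section{Where does genus zero come from?}

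We now impose the shape of the equations that appear in moonshine. Throughout this section, $f = q^{-1} + \sum_{n \geq 1} a_nq^n$ is a formal series with complex coefficients.

\begin{defn}
Let $p$ be prime. We say that $f$ satisfies a \textbf{modular equation of order} $p$ if there is a polynomial $\Phi_p \in \bC[X,Y]$ such that
\[ \Phi_p(f(\tau),Y) = (Y - f(p\tau))\prod_{b=0}^{p-1}\left(Y - f\left(\frac{\tau+b}{p}\right)\right). \]
\end{defn}

We assume that $f$ satisfies modular equations of two distinct prime orders $p_1$ and $p_2$. By Theorem \ref{thm:modularity}, the algebraic closure $\Omega$ of $\bC(f)$ in $\bK$ contains $q$ or $j$. In particular, $f$ converges when $\im\tau$ is large.

\subsection{Analytic continuation}

\begin{lem} \label{lem:continuation}
The series $f$ defines a holomorphic function on $\fH$. If $q \in \Omega$, then $f$ is a Laurent polynomial in $q$.
\end{lem}
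\begin{proof}
The roots of $\Phi_p(f(p\tau),Y)$ are $f(p^2\tau)$ and the $f(\tau + b/p)$. By comparing leading terms, we see that they are distinct, and that $f(\tau)$ is the only root common to $p = p_1$ and $p = p_2$. Taking a greatest common divisor, we find that $f(\tau)$ is a rational function of $f(p_1\tau)$ and $f(p_2\tau)$. It is also integral over $\bC[f(p_1\tau)]$. Thus, if $f$ is holomorphic for $\im\tau > y > 0$, then it is holomorphic for $\im\tau > y/2$. This proves the first claim.

In the same way, $f(\tau)$ is a rational function of $f(\tau/p_1)$ and $f(\tau/p_2)$, and is integral over $\bC[f(\tau/p_1)]$. If $f$ is algebraic over $\bC(q)$, then it continues analytically from the first quadrant to the half-disc $\{|\tau| < \epsilon,\ \operatorname{Re}\tau > 0\}$ for some $\epsilon > 0$. The relation lets us double $\epsilon$ repeatedly, so $f$ continues to the right half-plane, and by periodicity to $\bC$. An algebraic function of $q$ that is holomorphic on $\bC^\times$ is a Laurent polynomial.
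\end{proof}

\subsection{The tree}

Let $p$ be either of our primes. Let $B$ be the group of maps $\tau \mapsto p^k\tau + b$ with $k \in \bZ$ and $b \in \bZ[1/p]$. It is generated by $\tau \mapsto \tau+1$ and $\tau \mapsto p\tau$, so it preserves $\Omega$.

We set $\cT = \{f \circ \beta \mid \beta \in B\}$, and join each $h \in \cT$ to the $p+1$ roots of $\Phi_p(h,Y)$. The stabilizer of $f$ in $B$ is the group of integer translations, so $f \circ \beta \mapsto \beta^{-1}(\bZ_p)$ identifies $\cT$ with the tree of balls in $\bQ_p$. This is the Bruhat-Tits tree of $PGL_2(\bQ_p)$. Its ends form $\bP^1(\bQ_p)$, and the vertices $f(p^k\tau)$, $k \geq 0$, form the ray from $f$ to $\infty$.

We write $\{\tau,h\}$ for the Schwarzian derivative of $\tau$ with respect to a nonconstant $h \in \bK$. This is an element of $\bK$, since $d\tau/dh$ is.

\begin{lem} \label{lem:schwarzian}
$\{\tau,f\}$ is a rational function of $f$.
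\end{lem}
\begin{proof}
Let $h_0 \in \Omega$ be $q$ or $j$. In either case, it is classical that $\{\tau,h_0\} \in \bC(h_0)$. For nonconstant $h \in \Omega$, set $R_h = \{\tau,h\}\,dh^2$. The chain rule $R_h = R_{h_0} + \{h_0,h\}\,dh^2$ shows that $R_h$ is a quadratic differential of $\Omega$, and that for $g \in \Aut(\Omega/\bC)$,
\[ c(g) = g(R_h) - R_{g(h)} \]
does not depend on $h$. We have $c(gg') = c(g) + g(c(g'))$. Furthermore, $c$ vanishes on $\Gal(\Omega/\bC(h_0))$, and on the group $B^*$ of substitutions by elements of $B$.

Let $G$ be the stabilizer of the set $\cT$ in $\Aut(\Omega/\bC)$, and let $U_f = \Gal(\Omega/\bC(f))$. An automorphism $g$ takes the roots of $\Phi_p(h,Y)$ bijectively to those of $\Phi_p(g(h),Y)$, so $U_f \subset G$ by connectedness of $\cT$. Since $B^*$ is transitive on $\cT$, we have $G = U_fB^*$. Hence $c(G) = c(U_f)$, and this set is finite because $c$ vanishes on a finite index subgroup of $U_f$.

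The cocycle identity shows that $B^*$ permutes $c(G)$. Thus any element $\psi(q)(dq/q)^2$ of $c(G)$ satisfies $p^{2k}\psi(q^{p^k}) = \psi(q)$ for some $k \geq 1$. Comparing leading terms, we get $\psi = 0$. Taking $h = f$, we conclude that $\{\tau,f\}$ is fixed by $U_f$.
\end{proof}

\begin{lem} \label{lem:degree-one}
If $q \in \Omega$, then $f = q^{-1} + \xi q$ for some $\xi \in \bC$. If $j \in \Omega$, then the stabilizer $\Gamma$ of $f$ in $PSL_2(\bR)$ is commensurable with $PSL_2(\bZ)$, and $f$ is a Hauptmodul for $\Gamma$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:schwarzian}, any two local inverses of $f$ have the same Schwarzian derivative. Hence, if $f(\tau_0) = f(\tau_1)$ and neither point is critical, there is a M\"obius transformation $\gamma$ with $\gamma\tau_0 = \tau_1$ and $f \circ \gamma = f$ near $\tau_0$.

Suppose $q \in \Omega$, so $f$ is a Laurent polynomial, and suppose its top degree is $n \geq 2$. Then we may choose $\tau_0, \tau_1 \in \bC$ with $\tau_1 - \tau_0 \notin \bZ$. Since $f$ is unbounded as $\tau \to i\infty$, the map $\gamma$ fixes $\infty$, so $\gamma\tau = \lambda\tau + b$. Multiplication by $\lambda$ permutes the exponents of $f$, whose extremes are $-1$ and $n$. This forces $\lambda = 1$, and then $b \in \bZ$, a contradiction.

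Now suppose $j \in \Omega$. As in Corollary \ref{cor:finite-index}, $f$ is a modular function for a finite index subgroup of $PSL_2(\bZ)$. The stabilizer of a nonconstant holomorphic function is discrete, so $\Gamma$ is commensurable with $PSL_2(\bZ)$. The orbit $\Gamma\infty$ is dense in the boundary of $\fH$, so $f$ is unbounded near every boundary point.

For $\tau_0,\tau_1 \in \fH$ and $\gamma$ as above, the identity $f \circ \gamma = f$ holds on the nonempty connected set $\fH \cap \gamma^{-1}\fH$. It follows that neither of the discs $\fH$ and $\gamma^{-1}\fH$ contains a boundary point of the other. They are therefore equal, and $\gamma \in \Gamma$. Thus $f$ has degree one on the compactification of $\Gamma \backslash \fH$.
\end{proof}

\subsection{The level}

We use two facts about $SL_2(\bZ[1/p])$. First, for any nonzero ideals $I$ and $I'$, the upper unipotent matrices with entry in $I$ and the lower unipotent matrices with entry in $I'$ generate a subgroup of finite index \cite{V72}, \cite{L81}. Second, every subgroup of finite index contains a principal congruence subgroup, whose level we may take to be prime to $p$ \cite{Me67}, \cite{S70}.

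\begin{lem} \label{lem:level}
If $j \in \Omega$, then $\Gamma$ contains the image of $\Gamma(M)$ for some $M$ prime to $p$.
\end{lem}
\begin{proof}
We view the elements of $\cT$ as functions on $\fH$. Let $G_p = \Gamma B$, which is the set of $g \in PGL_2(\bQ)^+$ with $f \circ g \in \cT$. By connectedness, composition with any such $g$ is an automorphism of $\cT$. Hence $G_p$ is a group, acting on the tree by $g * h = h \circ g^{-1}$, and $\Gamma$ is the stabilizer of the vertex $f$. On $B$, this action agrees with the standard action through $PGL_2(\bQ_p)$. We will show that the two actions agree on all of $G_p$.

The elements of $\Gamma$ fixing $\infty \in \bP^1(\bQ)$ are the integer translations, so the stabilizer of $\infty$ in $G_p$ is $B$. Let $g \in G_p \setminus B$, and set $y = g\infty \in \bQ$. For a suitable $k \geq 1$, the map $\beta(\tau) = p^k(\tau - y) + y$ lies in $B$, and the only ends it fixes are $y$ and $\infty$. Since $g^{-1}\beta g$ fixes $\infty$, it lies in $B$, so $\beta$ fixes the end $g * \infty$.

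Suppose $g * \infty = \infty$, and write $g = \gamma\beta'$ with $\gamma \in \Gamma$ and $\beta' \in B$. Then $\gamma$ fixes the ray from $f$ to $\infty$, so $f(p^n\gamma\tau) = f(p^n\tau)$ for all $n \geq 0$. Comparing growth in $n$ gives $\im\gamma\tau = \im\tau$ for all $\tau$. Then $\gamma$ is a translation and $g \in B$, a contradiction.

Thus $g * \infty = g\infty$ for all $g \in G_p$, and the two actions agree on the orbit $G_p\infty$. This orbit contains a coset of $\bZ[1/p]$, so it is dense in the space of ends, and the two actions agree on the tree. In particular, $\Gamma = G_p \cap PGL_2(\bZ_p)$.

The group $G_p$ contains the upper unipotent matrices over $\bZ[1/p]$. It also contains $\left(\begin{smallmatrix} 1 & 0 \\ c & 1 \end{smallmatrix}\right)$ for some positive integer $c$, and conjugation by powers of $\tau \mapsto p\tau$ then yields all lower unipotent matrices with entry in $c\bZ[1/p]$. By the two facts above, $G_p$ contains the image of $\Gamma(M)$ for some $M$ prime to $p$, and this image lies in $PGL_2(\bZ_p)$.
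\end{proof}

\begin{thm} \label{thm:genus-zero}
Let $p_1$ and $p_2$ be distinct primes, and let $f \in q^{-1} + q\bC[[q]]$ satisfy modular equations of orders $p_1$ and $p_2$. Then one of the following holds:
\begin{enumerate}
\item $f = q^{-1} + \xi q$, where $\xi = 0$ or $\xi^{\gcd(p_1-1,\,p_2-1)} = 1$.
\item $f$ is the Hauptmodul of a genus zero group that contains $\Gamma_1(N)$ with finite index, for some $N$ prime to $p_1p_2$.
\end{enumerate}
For each pair of primes, there are only finitely many such $f$.
\end{thm}
\begin{proof}
If $q \in \Omega$, then $f = q^{-1} + \xi q$ by Lemma \ref{lem:degree-one}. The sum $q^{-p} + \xi q^p$ of the roots of $\Phi_p(f,Y)$ is a polynomial in $f$. If $\xi \neq 0$, it is therefore invariant under $q \mapsto 1/(\xi q)$, and this gives $\xi^{p-1} = 1$ for both primes.

If $j \in \Omega$, then $f$ is a Hauptmodul by Lemma \ref{lem:degree-one}. By Lemma \ref{lem:level}, it is invariant under $\Gamma(M_1)$ and $\Gamma(M_2)$ with $p_i \nmid M_i$. These generate $\Gamma(N)$ for $N = \gcd(M_1,M_2)$, and adjoining $\tau \mapsto \tau+1$ yields $\Gamma_1(N)$.

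For finiteness, let $p = p_1$. By comparing pole orders, we see that $\Phi_p$ is the sum of $Y^{p+1} - X^pY^p$ and a combination of the finitely many monomials $X^iY^k$ with $i + pk < p^2 + p$. The coefficient of $q^{n+1}$ in $q^{p^2+p}\Phi_p(f(q),f(q^p))$ is $-pa_n$ plus a polynomial in $a_1,\ldots,a_{n-1}$ and the coefficients of $\Phi_p$. Hence each $a_n$ is a polynomial in the coefficients of $\Phi_p$. Both modular equations impose polynomial conditions, so the solutions $f$ are in bijection with a Zariski closed subset of a finite dimensional complex affine space. There are only countably many finitely generated subgroups of $PGL_2(\bQ)$, so this set is countable by what we have proved, and therefore finite.
\end{proof}

\begin{rem}
For $g \in \Aut V^\natural$, complete replicability gives the McKay-Thompson series $T_g$ a modular equation of every prime order $p \equiv 1 \pmod{|g|}$ \cite{CG97}. Theorem \ref{thm:genus-zero}, applied to any two of these, can replace the function-theoretic input to Theorem 5.1 of \cite{C22}. It makes no use of the integrality of traces.
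\end{rem}

\section{Open problems}

\begin{enumerate}
\item Is there a direct vertex-algebraic reason for $T_g(\tau)$ and $T_g(p\tau)$ to be algebraically dependent? The equations now come from the monster Lie algebra, together with their exact shape. By Theorem \ref{thm:modularity}, an argument that produced any relation at all, for two primes, would already lead to modular functions.
\item What happens if the two relations may have coefficients in $\bC(q)$? It is natural to guess that $f$ is algebraic over $\bC(q,j)$. The main new difficulty is that the analogue of \eqref{eq:hyp} can fail, as it does for the linear equations in \cite{AB17}.
\item Does Theorem \ref{thm:rigidity} extend to correspondences that commute only as multivalued maps? We have used commuting lifts to $\Omega$, which the $q$-expansion supplies for free.
\item Is there an analogue in positive characteristic? Wild ramification breaks the upper bound in \eqref{eq:hurwitz}, and both Frobenius and Drinfeld modular curves would have to appear in the answer.
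\item Can these methods reach the quasi-replicable series of Carnahan and Urano \cite{CU21}, which arise from integral representations of subgroups of the monster? Their recursions hold only in degrees prime to a fixed integer, and we do not know how to extract an algebraic relation from them.
\end{enumerate}

\end{document}
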